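\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\theoremstyle{plain}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Corollary}[Lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\newtheorem{Example}[Lemma]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Gad}{G_{\mathrm{ad}}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pt}[1]{\par\smallskip\noindent\underline{#1}\ }

\title{The Characters of Chevalley Groups over Commutative Rings}
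\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a sandwich theorem for the characters (extremal traces) of Chevalley groups of rank at least two over arbitrary commutative rings. It bounds the support of a character in terms of its kernel, uniformly in the ring. We deduce a classification of the characters of the elementary group $E(\Phi,R)$ for every Noetherian ring $R$, provided $R/2R$ is finite in types $B$, $C$, $F$ and $R/6R$ is finite in type $G$. This removes the stable range condition from the theorem of Lavi and Levit and covers the universal lattices $\SL_n(\Z[x_1,\dots,x_k])$ for all $n\geq3$ and all $k$. We also obtain an analogue of the Stuck--Zimmer theorem over integral domains.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
A \emph{trace} on a group is a positive definite class function $\varphi$ with $\varphi(1)=1$, and a \emph{character} is an extreme point of the set of traces. In the 1960's, E.~Thoma identified the characters with the representations generating finite factors (see \cite{bdlh}). The indicator function of a normal subgroup is a trace, so describing the characters of a group refines the problem of describing its normal subgroups.

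In 1965, A.~A.~Kirillov \cite{kirillov} found the characters of $\SL_n$ over infinite fields for $n\geq3$. In 2007, B.~Bekka \cite{bekka} proved that for every character $\varphi$ of $\SL_n(\Z)$, $n\geq3$,
\begin{equation}
\varphi\text{ factors through a finite quotient or vanishes outside the centre.}
\end{equation}
Theorems of this kind were then obtained by J.~Peterson and A.~Thom \cite{pt} for certain groups $\SL_2$, and by several authors for lattices of higher rank, see \cite{bh,dgghl} and the references there.

Over a ring such as $\Z[x]$ there are many normal subgroups of infinite index, and the answer has to involve ideals. In 2020, O.~Lavi and A.~Levit \cite{ll} classified the characters of the elementary group $E_n(R)$ of a finitely generated commutative ring $R$, assuming that $n$ exceeds both $2$ and the stable range of $R$. For $\SL_n(\Z[x_1,\dots,x_k])$ their proof requires $n>k+2$. They asked whether the stable range condition is necessary and whether other root systems can be treated \cite[Further questions (2) and (4)]{ll}.

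Let $\Phi$ be a reduced irreducible root system of rank at least $2$ and $G$ the simply connected Chevalley group of type $\Phi$. Put
\[N=1\text{ in types }A,D,E,\qquad N=2\text{ in types }B,C,F,\qquad N=6\text{ in type }G.\]
For an ideal $K$ of a commutative ring $R$, let $K^*$ consist of those $r\in R$ for which $\fb r\subseteq K$, where $\fb$ is some product of copies of $NR$ and of maximal ideals of finite index. Our main result says that if $R$ is \emph{any} commutative ring and $E(R)\subseteq\Gamma\subseteq G(R)$, then for every character $\varphi$ of $\Gamma$
\begin{equation}\label{main}
\exists\text{ ideal }K:\quad \varphi=1\text{ on }E(R,K)\quad\text{and}\quad\varphi=0\text{ outside }C(R,K^*).
\end{equation}
Here $E(R,K)$ is the relative elementary subgroup and $C(R,K^*)$ the full congruence subgroup. The precise statement, Theorem \ref{thm:main}, is uniform: for the elements $g$ with $|\varphi(g)|\geq\eps$, the number of factors of $\fb$ and the indices of the maximal ideals are bounded in terms of $\Phi$ and $\eps$ only. For finite rings this is a non-explicit analogue of D.~Gluck's bound on character ratios over finite fields \cite{gluck}.

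If $R$ is Noetherian and $R/NR$ is finite, then \eqref{main} leads to a bijective parametrization of the characters of $E(R)$ (Theorem \ref{thm:noeth}). The second condition is empty for simply laced $\Phi$. Thus the stable range condition of \cite{ll} is unnecessary, and the classification extends to the other root systems. When $R/NR$ is infinite, \eqref{main} still holds, but it does not resolve the $N$-torsion of $R/K$ and we do not claim a full classification. It does give operator algebraic superrigidity and the freeness of faithful ergodic actions over countably infinite domains in which $N\neq0$ (Corollary \ref{cor:domain}), for instance over $\Z[x_1,\dots,x_k]$ in all types.

The proof is built on the extraction equations of A.~Bak and R.~Preusser \cite{bp}. They derive a root element from a noncentral element by a single chain of commutators and conjugations, and exploit the freedom to shrink the entries of the chain. This suits characters. The set $\{\varphi\neq0\}$ is not a subgroup, but by a form of Bekka's vanishing lemma \cite[Lemma 16]{bekka} it is stable under sufficiently many commutators. We construct extraction equations which are \emph{multilinear} in their parameters and apply them to the generic element of $G$. The use of the generic element is due to A.~Stepanov \cite{step1,step2}. Our way of finding common fixed vectors of root subgroups in Proposition \ref{prop:root} follows \cite[Section 5]{bekka}, and the form of the Noetherian classification is that of \cite{ll}.

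Section \ref{s2} fixes notation and Section \ref{s3} collects facts on Chevalley groups. Section \ref{s4} introduces a uniform substitute for the finiteness of a module. In Section \ref{s5} we prove the Extraction Theorem, and in Section \ref{s6} we study traces on root subgroups. Section \ref{s7} contains the proof of \eqref{main}, followed by its consequences for Noetherian rings and for domains.

\section{Notation}\label{s2}
In a group we write ${}^hg=hgh^{-1}$, $[g,h]=ghg^{-1}h^{-1}$ and $[g,h_1,\dots,h_k]=[[g,h_1,\dots,h_{k-1}],h_k]$. We will use the identity
\begin{equation}\label{comm}
[wz,y]={}^w[z,y]\,[w,y].
\end{equation}
Rings are commutative with $1$. If $\fd$ is an ideal and $y$ an element of $R$, then $(\fd:y)=\{r\in R\mid ry\in\fd\}$. The compact dual $\hat R$ of the discrete group $(R,+)$ is an $R$-module by $(r\chi)(a)=\chi(ra)$, and $I^\perp\subseteq\hat R$ is the annihilator of an ideal $I$.

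The root system $\Phi$ and the integer $N$ are fixed. All constants may depend on $\Phi$, but never on a ring, a module or a trace. In the simply laced case all roots count as long. We fix a system of positive roots and denote its highest root by $\gamma$.

\section{Chevalley groups}\label{s3}
\subsection{Elementary and congruence subgroups}
Let $\g$ be the Lie algebra of $G$ over $\Z$. It is spanned by the root vectors $e_\alpha$ and the elements $h_\alpha=[e_\alpha,e_{-\alpha}]$. The kernel of $\Ad:G\to\operatorname{GL}(\g)$ is the scheme-theoretic centre of $G$, and the quotient by it is the adjoint group $\Gad$.

Let $I$ be an ideal of $R$. We write $x_\alpha(r)$ for the root elements, and we put $X_\alpha(I)=x_\alpha(I)$ and $E(I)=\langle X_\alpha(I)\mid\alpha\in\Phi\rangle$. The normal closure of $E(I)$ in $E(R)$ is $E(R,I)$. The kernels of $G(R)\to G(R/I)$ and $G(R)\to\Gad(R/I)$ are $G(R,I)$ and $C(R,I)$. For $g\in G(R)$, let $J(g)$ be the ideal generated by the entries of $\Ad(g)-1$. Thus $g\in C(R,I)$ if and only if $J(g)\subseteq I$, and
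\begin{equation}\label{central}
[C(R,I),G(R)]\subseteq G(R,I).
\end{equation}
If $I^2=0$, then $G(R,I)\cong\g\otimes I$ equivariantly, and likewise for $\Gad$.

For $\beta\neq-\alpha$ the Chevalley commutator formula reads
\[[x_\alpha(a),x_\beta(b)]=\prod_{i,j\geq1,\ i\alpha+j\beta\in\Phi}x_{i\alpha+j\beta}(n_{\alpha\beta ij}a^ib^j).\]
If $\alpha+\beta$ is a root, the integer $n_{\alpha\beta}=n_{\alpha\beta11}$ divides $N$. So do the nonzero Cartan integers of nonproportional roots. We need the following known result.

\begin{Theorem}[G.~Taddei \cite{taddei}, L.~N.~Vaserstein \cite{vas}]\label{thm:tv}
For every ring $R$ and ideal $I$, the group $E(R,I)$ is normal in $G(R)$ and contains $[G(R,I),E(R)]$. It is generated by the elements ${}^{x_{-\alpha}(r)}x_\alpha(a)$ with $\alpha\in\Phi$, $r\in R$ and $a\in I$.
\end{Theorem}

The next two lemmas are standard. We include proofs to keep track of $N$.

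\begin{Lemma}\label{lem:square}
We have $X_\alpha(NI^2)\subseteq\langle X_\delta(I)\mid\delta\neq\pm\alpha\rangle$ for every root $\alpha$, and $E(R,NI^2)\subseteq E(I)$.
\end{Lemma}
\begin{proof}
Write $\alpha$ as a sum $\beta+\delta$ of two roots. For $a,b\in I$, solve the commutator formula for $[x_\beta(a),x_\delta(b)]$ for its factor $x_\alpha(n_{\beta\delta}ab)$. This gives the first inclusion. The second follows from Theorem \ref{thm:tv}, since ${}^{x_{-\alpha}(r)}X_\delta(I)\subseteq E(I)$ for $\delta\neq\alpha$.
\end{proof}

\begin{Lemma}\label{lem:span}
There is a finite set $\Sigma\subseteq E(\Z)$ such that the groups $H(I)=\langle{}^dX_\gamma(I)\mid d\in\Sigma\rangle$ have the following properties for all $R$ and $I$.
\begin{enumerate}[(a)]
\item $E(NI)\subseteq H(I)$.
\item The $\Z$-span of $\{\Ad(d)e_\gamma\mid d\in\Sigma\}$ contains $N\g$. Hence $G(R,NI)\subseteq H(I)$ if $I^2=0$.
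\end{enumerate}
\end{Lemma}
\begin{proof}
Root subgroups belonging to roots of equal length are conjugate under $E(\Z)$. So for (a) it suffices to treat one short root. Let $\beta$ (long) and $\delta$ (short) be simple roots spanning a subsystem $B_2$ or $G_2$, and let $a\in I$. For suitable $\Sigma$, the group $H(I)$ contains $X_\alpha(I)$ for all long $\alpha$ and the elements $u_\pm=[x_\beta(a),x_\delta(\pm1)]$. Up to long root elements with parameters in $I$, we have $u_+=x_{\beta+\delta}(\pm a)$ in $B_2$ and $u_+u_-=x_{\beta+2\delta}(\pm2a)$ in $G_2$. This proves (a).

Applying (a) to the ideal $(t)$ of $\Z[t]/(t^2)$, we see that the span contains every $Ne_\alpha$. Adjoin the sets $x_\alpha(1)\Sigma$ to $\Sigma$. The span then contains $N\Ad(x_\alpha(1))e_{-\alpha}=N(e_{-\alpha}+h_\alpha-e_\alpha)$, and (b) follows.
\end{proof}

\subsection{Iterated commutators}
\begin{Definition}
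An \emph{order} is a real linear form $\ell$ on the root lattice which is injective on $\Phi\cup\{0\}$. It determines a system of positive roots, whose highest root $\gamma_\ell$ is the root maximizing $\ell$. If $\ell(\alpha)>0$, an element of $x_\alpha(c)\langle X_\delta(R)\mid\ell(\delta)>\ell(\alpha)\rangle$ is said to have \emph{leading term} $x_\alpha(c)$. We write $U(R)$ for the group generated by the root subgroups of the fixed positive system. The group $X_\gamma(R)$ is central in $U(R)$.
\end{Definition}

\begin{Lemma}\label{lem:lead}
Let $\ell$ be an order and $\ell(\alpha)>0$. There are $\ell$-positive roots $\beta_1,\dots,\beta_k$, with $k=0$ only if $\alpha=\gamma_\ell$, and a divisor $\nu$ of a power of $N$ such that
\[[u,x_{\beta_1}(t_1),\dots,x_{\beta_k}(t_k)]=x_{\gamma_\ell}(\nu ct_1\cdots t_k)\]
whenever $u$ has leading term $x_\alpha(c)$ and $t_1,\dots,t_k\in R$.
\end{Lemma}
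\begin{proof}
If $\alpha=\gamma_\ell$, then $u=x_\alpha(c)$. Otherwise $\alpha+\beta$ is a root for some $\ell$-positive $\beta$. By \eqref{comm} and the commutator formula, $[u,x_\beta(t)]$ has leading term $x_{\alpha+\beta}(n_{\alpha\beta}ct)$. Continue in this way.
\end{proof}

\begin{Lemma}\label{lem:move}
\begin{enumerate}[(a)]
\item For any long roots $\alpha,\delta$ there are roots $\beta_1,\dots,\beta_k$ with $k\geq3$ and a divisor $\nu$ of a power of $N$ such that identically
\[[x_\alpha(c),x_{\beta_1}(t_1),\dots,x_{\beta_k}(t_k)]=x_\delta(\nu ct_1\cdots t_k).\]
\item For every root $\beta$ there is a long root $\delta$ such that $X_\delta$ commutes with $X_\beta$.
\item There is a sequence $Y_0=X_\gamma,Y_1,\dots,Y_r$ of $E(\Z)$-conjugates of $X_\gamma$, containing ${}^dX_\gamma$ for all $d\in\Sigma$, such that each pair $(Y_{i-1},Y_i)$ is $E(\Z)$-conjugate to a pair $(X_\alpha,X_\gamma)$ with $\alpha$ positive.
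\end{enumerate}
\end{Lemma}
\begin{proof}
Join distinct long roots $\alpha,\delta$ by an edge if $(\alpha,\delta)\geq0$. This graph is connected: if $(\alpha,\delta)<0$ and $\delta\neq-\alpha$, then $\alpha+\delta$ is a common neighbour, and from $\alpha$ to $-\alpha$ one passes through a third long root. For each edge there is an order $\ell$ with $\ell(\alpha)>0$ and $\gamma_\ell=\delta$, namely a small perturbation of $(\cdot,\delta)+\eta(\cdot,\alpha)$ with $\eta>0$ small. Applying Lemma \ref{lem:lead} along a walk of length at least $3$ gives (a). For (b), take $\delta=\gamma_\ell$ where $\ell(\beta)>0$.

For (c), join ${}^dX_\alpha$ to ${}^dX_\delta$ for all $d\in E(\Z)$ and all edges $\alpha,\delta$. Each such pair is conjugate to a pair of the required form, by the Weyl group. If $d=d'x_\beta(\pm1)$ and $\delta$ is as in (b), then ${}^dX_\delta={}^{d'}X_\delta$. By induction on the length of $d$, this larger graph is connected too. Take a walk through the required vertices.
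\end{proof}

\section{Small modules}\label{s4}
\begin{Definition}
Let $L\geq1$ be an integer. An \emph{$L$-ideal} of $R$ is a product of at most $L$ ideals, each of which is $NR$ or a maximal ideal of index at most $L$. A module, or an element of a module, is \emph{$L$-small} if it is annihilated by an $L$-ideal.
\end{Definition}

A sum of an $L$-small and an $L'$-small submodule is $(L+L')$-small. If $\fb$ is an $L$-ideal and $\fb M$ is $L'$-small, then $M$ is $(L+L')$-small. A module with at most $L$ elements is $L$-small, as a composition series shows.

\begin{Lemma}\label{lem:small}
For all $L,m\geq1$ there is an $L'$ such that every module $M$ which is not $L'$-small has the following properties.
\begin{enumerate}[(a)]
\item There are $v_1,\dots,v_m\in M$ such that no difference $v_i-v_j$, $i\neq j$, is $L$-small.
\item There are submodules $M_1,\dots,M_s$, with $s\geq1$ and none of them $L$-small, such that every homomorphism from $M$ to an $L$-small module vanishes on all but at most $s/m$ of them.
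\end{enumerate}
\end{Lemma}
\begin{proof}
We may assume $L\geq m$. Put $n=mL(L+1)$ and $L'=\max(2Ln,L!+1)$. Let $\fr$ be the intersection of the maximal ideals of index at most $L$ which do not contain $N$, with $\fr=R$ if there are none. Every $L$-ideal contains $\fq=(N\fr)^L$.

\pt{case 1} Assume that $\fq^2M\neq0$. The submodule $T=\{v\mid\fq v=0\}$ contains all $L$-small elements. As $\fq$ does not annihilate $M/T$, this module has more than $L$ elements, and (a) follows. For (b), take $s=1$ and $M_1=\fq M$.

\pt{case 2} Assume that $\fq^2M=0$. Put $M'=N^{2L}M$ and $\bar R=R/\operatorname{Ann}(M')$, so that $\fr^{2L}\bar R=0$. In $R/\fr$ we have $N^{L!}=1$ and $t^{L!+1}=t$ for all $t$. Hence the nilradical of $\bar R$ is $\fr\bar R$, and every prime of $\bar R$ is maximal, has index at most $L!+1$ and does not contain $N$.

If $\bar R$ had only $l<n$ primes, with preimages $\m_1,\dots,\m_l$ in $R$, then $(N\m_1\cdots\m_l)^{2L}M=0$ and $M$ would be $L'$-small. So the zero-dimensional ring $\bar R$ has at least $n$ primes, and therefore contains nonzero orthogonal idempotents $f_1,\dots,f_n$. Choose $0\neq w_j\in f_jM'$.

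Let $\fb$ be an $L$-ideal. At most $L$ primes of $\bar R$ contain $\fb\bar R$, and each of them omits at most one $f_j$. For the remaining $j$ we have $\fb\bar R+(1-f_j)\bar R=\bar R$. Thus
\[w_j\in\fb w_j\quad\text{for all but at most $L$ indices }j.\]
Consequently a homomorphism to an $L$-small module kills all but at most $L$ of the $w_j$. Also, a sum with signs of more than $L$ distinct $w_j$ is not $L$-small, since an ideal annihilating the sum annihilates each term. Split the $w_j$ into $s=mL$ blocks of size $L+1$, and let $v_i$ be the sum of the $i$-th block. Then $v_1,\dots,v_m$ satisfy (a), and the modules $M_i=Rv_i$ satisfy (b).
\end{proof}

\section{The Extraction Theorem}\label{s5}
This section is purely algebraic. Its goal is Theorem \ref{thm:extr}, which we reduce to two special cases.

\subsection{Preliminary results}
\begin{Definition}
Let $B$ be a ring and $g\in G(B)$. An element $c\in B$ is \emph{extractable from $g$} if there are $k\geq0$ and $y_1,\dots,y_k\in E(B[t])$ such that $y_i(t+t')=y_i(t)y_i(t')$ and
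\begin{equation}\label{EE}
[g,y_1(t_1),\dots,y_k(t_k)]=x_\gamma(ct_1\cdots t_k)\quad\text{in }\Gad(B[t_1,\dots,t_k]).
\end{equation}
\end{Definition}

The following is a form of the usual dilation lemma.

\begin{Lemma}\label{lem:dil}
Let $B$ be a domain with $N\neq0$ and with fraction field $F$. For $d\in E(F)$ and $0\neq s\in B$ there is $0\neq s'\in B$ such that ${}^dE(s'B[t])\subseteq E(sB[t])$.
\end{Lemma}
\begin{proof}
By induction we may assume $d=x_\alpha(r)$. Choose $s_1\neq0$ with $s_1r^i\in sB$ for $0\leq i\leq3$. The commutator formula gives ${}^dX_\beta(s_1B[t])\subseteq E(sB[t])$ for $\beta\neq-\alpha$. By Lemma \ref{lem:square}, $s'=Ns_1^2$ works for $\beta=-\alpha$ as well.
\end{proof}

\subsection{The case of a domain}
\begin{Proposition}\label{prop:dom}
Let $B$ be a domain with $N\neq0$, and let $g\in G(B)$ satisfy $J(g)\neq0$. Then a nonzero element of $B$ is extractable from $g$.
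\end{Proposition}
\begin{proof}
Let $F$ be the fraction field. For $d\in E(F)$ and a long root $\delta$, call $(d,\delta)$ \emph{reachable} if
\[[g,y_1(t_1),\dots,y_k(t_k)]={}^dx_\delta(ct_1\cdots t_k)\]
for some $k\geq1$, $c\in F^*$ and $y_i(t)={}^{d_i}x_{\beta_i}(t)$ with $d_i\in E(F)$.

\pt{step 1} Some pair is reachable. By Lemma \ref{lem:span}(b) there is $h\in\Sigma$ such that $g'=h^{-1}gh$ does not fix $e_\gamma$. Take a Bruhat decomposition $g'=uwu'$, where $u,u'\in U(F)$ and $w$ normalizes the maximal torus. Then ${}^{g'}x_\gamma(t)={}^ux_\delta(\lambda t)$ for a long root $\delta$ and some $\lambda\in F^*$. Hence
\[[g,{}^hx_\gamma(t_1)]={}^{hu}v,\qquad v=x_\delta(\lambda t_1)x_\gamma(-t_1).\]
If $\delta=\gamma$, then $\lambda\neq1$ and $(hu,\gamma)$ is reachable. If $\delta\neq\pm\gamma$, choose an order $\ell$ positive on both roots. Then $v$ has leading term $x_\delta(\lambda t_1)$ or $x_\gamma(-t_1)$, and $(hu,\gamma_\ell)$ is reachable by Lemma \ref{lem:lead}.

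If $\delta=-\gamma$, choose a root $\beta$ with $\langle\beta,\gamma^\vee\rangle=1$ and an order $\ell$ positive on $\beta$ and $-\gamma$. As $X_\beta$ commutes with $X_\gamma$, the element $[v,x_\beta(t_2)]=[x_{-\gamma}(\lambda t_1),x_\beta(t_2)]$ has leading term $x_{\beta-\gamma}(n_{-\gamma,\beta}\lambda t_1t_2)$. Again Lemma \ref{lem:lead} applies.

\pt{step 2} The pair $(1,\gamma)$ is reachable. As in \cite[Subsection 6.2]{bp}, we remove the conjugating element one factor at a time. By Lemma \ref{lem:move}(a), the reachability of $(d,\delta)$ does not depend on $\delta$. If $d=d'x_\beta(r)$, choose $\delta$ as in Lemma \ref{lem:move}(b). Then ${}^dx_\delta(t)={}^{d'}x_\delta(t)$, so we can replace $d$ by $d'$.

\pt{step 3} In the equation for $(1,\gamma)$, substitute $st_i$ for each $t_i$. By Lemma \ref{lem:dil} we can choose $0\neq s\in B$ such that $y_i(st)\in E(B[t])$ for all $i$ and $cs^k\in B$. Thus $cs^k$ is extractable.
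\end{proof}

\subsection{The case $J(g)^2=0$}
\begin{Proposition}\label{prop:nil}
Suppose that $N$ is not a zero divisor in $B$. If $g\in G(B)$, $J=J(g)\neq0$ and $J^2=0$, then a nonzero element of $B$ is extractable from $g$.
\end{Proposition}
\begin{proof}
The image of $g$ in $\Gad(B)$ is a nonzero element $X$ of
\[\operatorname{Lie}(\Gad)\otimes J=\operatorname{Hom}(\Z\Phi,J)\oplus\bigoplus_{\alpha\in\Phi}Je_\alpha.\]
Over a polynomial ring, the commutator with $x_\beta(t)$ replaces $X$ by $X-\Ad(x_\beta(t))X$.

Let $Y\neq0$ be homogeneous of weight $\lambda\in\Phi\cup\{0\}$, with $\lambda\neq\gamma$. We claim that $[e_\beta,Y]\neq0$ for some positive root $\beta$. If $\lambda$ is positive, take $\beta$ with $\lambda+\beta\in\Phi$. If $\lambda=0$, take a simple root $\beta$ with $Y(\beta)\neq0$. If $\lambda$ is negative and $Y=ce_\lambda$, take $\beta=-\lambda$. Then $[e_\beta,Y]=c\beta^\vee$, which is nonzero because some Cartan integer $\langle\delta,\beta^\vee\rangle$ divides $N$.

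Order the weights by an order defining the positive system. Suppose that the lowest nonzero component of $X$ is $Y$, of weight $\lambda\neq\gamma$, and choose $\beta$ as above. The lowest component of $X-\Ad(x_\beta(t))X$ is then $-t[e_\beta,Y]$, of weight $\lambda+\beta$. Repeating this with new variables, we reach an element with lowest component $ct_1\cdots t_ke_\gamma$, where $c\neq0$. It has no other components, so it equals $x_\gamma(ct_1\cdots t_k)$.
\end{proof}

\subsection{General case}
\begin{Theorem}[Extraction Theorem]\label{thm:extr}
Let $\cO$ be a Noetherian ring, $g\in G(\cO)$ and $\fd$ an ideal such that $(\fd:N)=\fd$ and $J(g)\not\subseteq\fd$. Then there are $y,c\in\cO$ with $yc\notin\fd$ such that, over $\cO/(\fd:y)$, the image of $c$ is extractable from the image of $g$.
\end{Theorem}
\begin{proof}
Put $J=J(g)$. Choose $\fa=(\fd:y)$ maximal among the ideals of this form which do not contain $J$. Then $N$ is not a zero divisor modulo $\fa$, and it suffices to extract an element which is nonzero modulo $\fa$.

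If $\fa$ is prime, apply Proposition \ref{prop:dom}. Otherwise there are $a,b\notin\fa$ with $ab\in\fa$. Since $(\fd:ya)$ properly contains $\fa$, we have $aJ\subseteq\fa$. So for $j\in J$ the ideal $(\fd:yj)$ contains $a$, and maximality gives $jJ\subseteq\fa$. Thus $J^2\subseteq\fa$, and Proposition \ref{prop:nil} applies.
\end{proof}

\section{Traces and root subgroups}\label{s6}
\subsection{Preliminary results}
We recall some basic facts, see \cite[Chapter 11]{bdlh}. A trace $\varphi$ on a group $\Gamma$ has the form $\tau\circ\pi$, where $\pi$ is its GNS representation and $\tau$ is a faithful normal tracial state on $\cM=\pi(\Gamma)''$. It is a character if and only if $\cM$ is a factor. We have $\ker\pi=\{g\mid\varphi(g)=1\}$.

For a subgroup $S$, let $p(S)\in\cM$ be the projection onto the $S$-fixed vectors. It lies in the strongly closed convex hull of $\pi(S)$. We write $\varphi[S]=\tau(p(S))$. Then
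\begin{equation}\label{inf}
\varphi[S]=\inf\{\varphi(a^*a)\mid a\in\mathbb{C}[\Gamma]\text{ is a convex combination of elements of }S\}.
\end{equation}
If $\Gamma$ is countable, then $\varphi=\int\psi\,d\sigma(\psi)$ for a probability measure $\sigma$ on the characters, and
\begin{equation}\label{bary}
\varphi[S]=\int\psi[S]\,d\sigma(\psi).
\end{equation}
Indeed, $\psi[S]=\lim_n\psi(\kappa^{*2n})$ for any symmetric probability measure $\kappa$ with support $S$. We abbreviate $p(X_\alpha(I))$ to $p_\alpha(I)$.

\begin{Definition}
Let $E(R)\subseteq\Gamma\subseteq G(R)$. The \emph{level} of a character of $\Gamma$ is the largest ideal $K$ such that $E(R,K)\subseteq\ker\pi$.
\end{Definition}

By Theorem \ref{thm:tv} the projections $p(E(R,I))$ are central. So for a character of level $K$,
\begin{equation}\label{zeroone}
p(E(R,I))\neq0\quad\Longrightarrow\quad I\subseteq K.
\end{equation}

\begin{Lemma}\label{lem:dec}
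Let $R$ be countable and $\varphi$ a trace on $E(R)$. Suppose that $\varphi=1$ on $E(R,K)$ and that $\varphi[E(R,cR)]=0$ for all $c\notin K$. Then $\sigma$-almost every character has level $K$.
\end{Lemma}
\begin{proof}
Apply \eqref{bary} to $E(R,K)$ and to the countably many groups $E(R,cR)$.
\end{proof}

The next lemma lets a trace follow an extraction equation.

\begin{Lemma}\label{lem:iter}
For $0<\eps\leq1$, $k\geq0$ and $L\geq1$ there are $\eps'=\eps'(\eps,k)>0$ and $L'=L'(\eps,k,L)$ with the following property. Let $\varphi$ be a trace on a group $\Gamma$ and let $|\varphi(g)|\geq\eps$. Let $f$ be a homomorphism defined on $\Gamma$, let $y_1,\dots,y_k:(R,+)\to f(\Gamma)$ be homomorphisms, and let $v$ be an element of an $R$-module such that $v$ is not $L'$-small. Then there are $t_1,\dots,t_k\in R$ and $g'\in\Gamma$ such that
\[|\varphi(g')|\geq\eps',\qquad f(g')=[f(g),y_1(t_1),\dots,y_k(t_k)],\]
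and $t_1\cdots t_kv$ is not $L$-small.
\end{Lemma}
\begin{proof}
By induction it suffices to treat $k=1$. Take $m\geq2/\eps^2$. Lemma \ref{lem:small}(a), applied to $Rv$, gives $r_1,\dots,r_m\in R$ such that no $(r_j-r_i)v$ with $i\neq j$ is $L$-small. Choose $h_i\in\Gamma$ with $f(h_i)=y_1(r_i)$, and put $T=\frac1m\sum_i\pi({}^{h_i}g)$. Then $\tau(T)=\varphi(g)$, so
\[\eps^2\leq\tau(TT^*)=\frac1m+\frac1{m^2}\sum_{i\neq j}\varphi([g,h_i^{-1}h_j]).\]
Hence some $g'=[g,h_i^{-1}h_j]$ with $i\neq j$ satisfies $|\varphi(g')|\geq\eps^2/2$. Take $t_1=r_j-r_i$.
\end{proof}

\begin{Lemma}\label{lem:av}
Let $\varphi$ be a trace on a subgroup of $G(R)$ containing $g$, $X_\beta(R)$ and $X_\gamma(R)$. If $\pi([g,x_\beta(t)])=\pi(x_\gamma(ct))$ for all $t\in R$, then $|\varphi(g)|\leq\varphi[X_\gamma(cR)]$.
\end{Lemma}
\begin{proof}
We have $\varphi(g)=\varphi({}^{x_\beta(t)}g)=\tau(\pi(x_\gamma(-ct))\pi(g))$ for all $t$. Passing to the closed convex hull gives $\varphi(g)=\tau(p_\gamma(cR)\pi(g))$, and the inequality follows.
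\end{proof}

\subsection{The unipotent group}
\begin{Lemma}\label{lem:U}
For $0<\eta\leq1$ there is an $L$ with the following property. Let $\psi$ be a trace on $U(R)$ such that $\psi(x_\gamma(r))=\chi(r)$ for some $\chi\in\hat R$ and all $r$. If $\psi[X_\alpha(J)]\geq\eta$ for an ideal $J$ and a positive root $\alpha$, then the module $J\chi$ is $L$-small.
\end{Lemma}
\begin{proof}
The group $X_\gamma(R)$ acts by scalars, so $\psi[X_\gamma(I)]>0$ implies $I\chi=0$ for any ideal $I$. This settles the case $\alpha=\gamma$. For $\alpha\neq\gamma$, take $\beta_1,\dots,\beta_k$ and $\nu$ from Lemma \ref{lem:lead}, and choose $h\geq1$ with $\nu\mid N^h$.

Put $L_1=L'(\eta/2,k-1,h)$, take $m\geq2/\eta$, and let $L$ be given by Lemma \ref{lem:small} for $L_1$ and $m$. Suppose that $J\chi$ is not $L$-small. Then there are $a_1,\dots,a_m\in J$ such that no $(a_i-a_j)\chi$ with $i\neq j$ is $L_1$-small. Applying \eqref{inf} to the average of the $x_\alpha(a_i)$, we find such a difference $a=a_i-a_j$ with $|\psi(x_\alpha(a))|\geq\eta/2$.

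Lemma \ref{lem:iter}, with $f$ the identity and $v=a\chi$, yields
\[u=[x_\alpha(a),x_{\beta_1}(t_1),\dots,x_{\beta_{k-1}}(t_{k-1})],\qquad b=at_1\cdots t_{k-1},\]
such that $\psi(u)\neq0$ and $b\chi$ is not $h$-small. But $[u,x_{\beta_k}(t)]=x_\gamma(\nu bt)$ for all $t$. Lemma \ref{lem:av} gives $\nu b\chi=0$, a contradiction. Finally take the largest $L$ over all $\alpha$.
\end{proof}

\begin{Lemma}\label{lem:step}
For $0<\eta\leq1$ and $L\geq1$ there is an $L'$ with the following property. Let $\varphi$ be a trace on $U(R)$ which equals $1$ on $X_\gamma(K)$, and let $J\supseteq K$ be an ideal such that $J/K$ is not $L'$-small. Then there is an ideal $J'$ between $K$ and $J$ such that $J'/K$ is not $L$-small and
\[\tau\big(p_\alpha(J)(1-p_\gamma(J'))\big)\leq2\eta\quad\text{for all positive roots }\alpha.\]
\end{Lemma}
\begin{proof}
We may assume that $L$ is at least the constant of Lemma \ref{lem:U}. Let $P$ be the regular spectral measure on $\hat R$ of $r\mapsto\pi(x_\gamma(r))$, and let $\mu_\varphi=\tau\circ P$. The values of $P$ are central, and $P(I^\perp)=p_\gamma(I)$.

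\pt{step 1} Call an open set $O\subseteq\hat R$ \emph{good} if $\psi[X_\alpha(J)]\leq\eta$ for all positive $\alpha$ and all traces $\psi$ on $U(R)$ with $\mu_\psi(O)=1$. Let $\Omega$ be the complement of the union of the good sets.

Let $\chi\in\Omega$. For each open neighbourhood of $\chi$, choose a trace and a root witnessing that it is not good. Along a subnet the root $\alpha$ is constant and the traces converge pointwise to a trace $\psi$. Then $\psi(x_\gamma(r))=\chi(r)$, and $\psi[X_\alpha(J)]\geq\eta$ by \eqref{inf}. So $J\chi$ is $L$-small by Lemma \ref{lem:U}.

\pt{step 2} Let $Y$ be a Borel subset of a good set, with $\mu_\varphi(Y)>0$. The trace $u\mapsto\tau(\pi(u)P(Y))/\mu_\varphi(Y)$ has its measure concentrated on $Y$. Hence $\tau(p_\alpha(J)P(Y))\leq\eta\mu_\varphi(Y)$. Every compact set disjoint from $\Omega$ is a finite disjoint union of Borel subsets of good sets. By regularity,
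\[\tau\big(p_\alpha(J)(1-P(\Omega))\big)\leq\eta.\]

\pt{step 3} Let $L'$ be given by Lemma \ref{lem:small} for $L$ and $m=\lceil1/\eta\rceil$, and let $J_1/K,\dots,J_s/K$ be the submodules of $J/K$ from part (b). For $\chi\in\Omega\cap K^\perp$, the map $a\mapsto a\chi$ is a homomorphism from $J/K$ to an $L$-small module. So $\chi\in J_i^\perp$ for all but at most $\eta s$ indices $i$. Since $\mu_\varphi(K^\perp)=1$, some $i$ satisfies $\mu_\varphi(\Omega\setminus J_i^\perp)\leq\eta$. By step 2, $J'=J_i$ has the required property.
\end{proof}

\subsection{Fixed vectors of a root subgroup}
\begin{Proposition}\label{prop:root}
For $0<\eps\leq1$ there is an $L$ with the following property. Let $E(R)\subseteq\Gamma\subseteq G(R)$ and let $\varphi$ be a character of $\Gamma$ of level $K$. If $J\supseteq K$ is an ideal and $\varphi[X_\gamma(J)]\geq\eps$, then $J/K$ is $L$-small.
\end{Proposition}
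\begin{proof}
In steps 1--3 we assume $\Gamma=E(R)$. Take $\beta_1,\dots,\beta_k$ and $\nu\mid N^h$ from Lemma \ref{lem:move}(a) with $\alpha=\delta=\gamma$, and take $Y_0,\dots,Y_r$ from Lemma \ref{lem:move}(c). Put $n=\lfloor2/\eps\rfloor!$, $\eta=\eps/(4r)$ and $L_r=n+h+4$. Let $L_{i-1}$ be the constant of Lemma \ref{lem:step} for $\eta$ and $L_i$. We claim that $L=L_0$ works. Suppose that $J/K$ is not $L_0$-small.

\pt{step 1} Lemma \ref{lem:step} gives ideals $J=J_0\supseteq\dots\supseteq J_r\supseteq K$ such that $J_i/K$ is not $L_i$-small and the projections $p_i=p(Y_i(J_i))$ satisfy
\[p_{i-1}p_i=p_ip_{i-1},\qquad\tau(p_{i-1}(1-p_i))\leq2\eta.\]
Here we use that $\tau$ is invariant under conjugation. Put $q_i=p_0\wedge\dots\wedge p_i$. This is the meet of the subprojections $q_{i-1}$ and $p_{i-1}p_i$ of $p_{i-1}$. The formula $\tau(a\wedge b)+\tau(a\vee b)=\tau(a)+\tau(b)$ for projections gives $\tau(q_i)\geq\tau(q_{i-1})-2\eta$. So $q=q_r$ has trace at least $\eps/2$. With $I=J_r$, its range is fixed by $H(I)$.

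\pt{step 2} By Lemmas \ref{lem:square} and \ref{lem:span}, $H(I)$ contains $E(R,N^3I^2)$. Hence $N^3I^2\subseteq K$ by \eqref{zeroone}. Apply Lemma \ref{lem:span}(b) to the image of $N^2I$ in $R/K$, which has square zero. We obtain
\[\Lambda:=E(R,N^3I)\subseteq H(I)\cdot(E(R)\cap G(R,K)).\]
By Theorem \ref{thm:tv}, $\pi$ maps the last group into the centre of the factor $\cM$. Thus $\Lambda$ acts on the range of $q$ by scalars.

The projections onto the common eigenspaces of $\pi(\Lambda)$ lie in $\cM$, are mutually orthogonal, and are permuted by $E(R)$. One of them has trace at least $\eps/2$. Its orbit has at most $2/\eps$ members, and their sum is central, hence equal to $1$. The kernel $\Gamma_0$ of the action on this orbit has index at most $n$, and $[\Lambda,\Gamma_0]\subseteq\ker\pi$.

\pt{step 3} Let $\fa$ be the ideal generated by $\{t\mid x_{\beta_1}(t)\in\Gamma_0\}$. It has index at most $n$, so it contains an $n$-ideal. Since $\ker\pi$ is normal, step 2 and Lemma \ref{lem:move}(a) give $X_\gamma(\nu N^3\fa I)\subseteq\ker\pi$. By Lemma \ref{lem:span}(a), $\nu N^4\fa I\subseteq K$. Thus $I/K$ is $L_r$-small, a contradiction.

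\pt{step 4} Now let $\Gamma$ be arbitrary. For $c\notin K$ we have $\varphi[E(R,cR)]=0$ by \eqref{zeroone}. By \eqref{inf}, countably many ring elements suffice to witness this. Hence every finite subset of $R$ lies in a countable subring $R'$ such that $\varphi[E(R',cR')]=0$ for all $c\in R'\setminus K$.

By Lemma \ref{lem:dec} and \eqref{bary}, there is a character $\psi$ of $E(R')$ of level $K\cap R'$ with $\psi[X_\gamma(J\cap R')]\geq\eps$. So an $L$-ideal $\fb_{R'}$ of $R'$ satisfies $\fb_{R'}(J\cap R')\subseteq K$.

Choose an ultrafilter on the set of these subrings which contains $\{R'\mid a\in R'\}$ for each $a\in R$. For almost all $R'$, the ideal $\fb_{R'}$ has the same number of factors $NR'$, and its other factors are kernels of homomorphisms to the same fields $F_1,\dots,F_l$ of order at most $L$. These homomorphisms converge pointwise to homomorphisms $R\to F_i$. Their kernels, together with the factors $NR$, give an $L$-ideal of $R$ annihilating $J/K$.
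\end{proof}

\section{Sandwich classification of characters}\label{s7}
\subsection{General case}
\begin{Theorem}\label{thm:main}
For $0<\eps\leq1$ there is an integer $L=L(\Phi,\eps)$ with the following property. Let $R$ be a commutative ring, $E(R)\subseteq\Gamma\subseteq G(R)$, and $\varphi$ a character of $\Gamma$ of level $K$. If $g\in\Gamma$ and $|\varphi(g)|\geq\eps$, then $\fb J(g)\subseteq K$ for some $L$-ideal $\fb$ of $R$. In particular \eqref{main} holds.
\end{Theorem}
\begin{proof}
Let $\cO=\Z[G]$ and let $\mathbf g\in G(\cO)$ be the generic element. An element $g\in G(R)$ is a homomorphism $\cO\to R$, $c\mapsto c(g)$, and it carries $\mathbf g$ to $g$.

Let $\fd$ be the set of $c\in\cO$ with the following property: for every $\eps$ there is an $L$ such that $c(g)$ is $L$-small modulo $K$ for all $R,\Gamma,\varphi,g$ as in the theorem. Then $\fd$ is an ideal and $(\fd:N)=\fd$. Since $J(\mathbf g)$ is finitely generated, it suffices to show $J(\mathbf g)\subseteq\fd$.

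Suppose not. Theorem \ref{thm:extr} gives $y,c\in\cO$ with $yc\notin\fd$ and an equation \eqref{EE}, of length $k$ say, over $\cO/(\fd:y)$. We will show that $yc\in\fd$.

\pt{step 1} We choose the constants. Take $\beta_1,\dots,\beta_l$, with $l\geq3$, and $\nu\mid N^h$ from Lemma \ref{lem:move}(a) for $\alpha=\delta=\gamma$. Given $\eps$, put $\eps_1=\eps'(\eps,k)$ and $\eps_2=\eps'(\eps_1,l-1)$ as in Lemma \ref{lem:iter}. Let $L_1$ be the constant of Proposition \ref{prop:root} for $\eps_2$, and put
\[L_2=L'(\eps_1,l-1,L_1+h),\qquad L_3=L'(\eps,k,L_2).\]
Since $\fd$ is finitely generated, there is an $L_0$ such that for all $R,\Gamma,\varphi,g$ with $|\varphi(g)|\geq\eps$, some $L_0$-ideal $\fb$ multiplies the image of $\fd$ in $R$ into $K$.

Fix such data, and let $\fa$ be the ideal of $R$ generated by the image of $(\fd:y)$. Let $s\in\fb\,y(g)$, so that
\begin{equation}\label{kill}
s\fa\subseteq K.
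\end{equation}
We claim that $s\,c(g)$ is $L_3$-small modulo $K$. Assume the contrary.

\pt{step 2} Specialize \eqref{EE} to $R/\fa$. Apply Lemma \ref{lem:iter} to $f:\Gamma\to\Gad(R/\fa)$ and $v=s\,c(g)+K$. This is possible because $E(R)\to E(R/\fa)$ is surjective. We obtain $g'\in\Gamma$ and $a=c(g)t_1\cdots t_k$ such that
\[|\varphi(g')|\geq\eps_1,\qquad g'=x_\gamma(a)z\ \text{ with }z\in C(R,\fa),\]
and $sa$ is not $L_2$-small modulo $K$.

Apply Lemma \ref{lem:iter} again, with $f$ the identity and $v=sa+K$. We obtain $r_1,\dots,r_{l-1}\in R$ and
\[g''=[g',x_{\beta_1}(sr_1),x_{\beta_2}(r_2),\dots,x_{\beta_{l-1}}(r_{l-1})]\]
such that $|\varphi(g'')|\geq\eps_2$ and $b=sar_1\cdots r_{l-1}$ is not $(L_1+h)$-small modulo $K$.

\pt{step 3} We follow the error term $z$ through these commutators, using \eqref{comm}. The entries of $\Ad(z)-1$ lie in $\fa$, and those of $\Ad(x_{\beta_1}(sr_1))-1$ lie in $sR$. By \eqref{kill} the two matrices commute modulo $K$. So after the first commutator the error lies in $C(R,K)$. After the second it lies in $G(R,K)$, by \eqref{central}. From the third on it lies in $E(R,K)$, by Theorem \ref{thm:tv}. As $l\geq3$,
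\[[g'',x_{\beta_l}(t)]\equiv x_\gamma(\nu bt)\pmod{E(R,K)}\quad\text{for all }t\in R.\]
Lemma \ref{lem:av} gives $\varphi[X_\gamma(\nu bR+K)]\geq\eps_2$. By Proposition \ref{prop:root}, $\nu b$ is $L_1$-small modulo $K$. This contradicts step 2 and proves the claim.

\pt{step 4} Every element of the image of $\fb\,y(g)c(g)$ in $R/K$ is therefore $L_3$-small. By Lemma \ref{lem:small}(a) with $m=2$, this module is $L_4$-small for a constant $L_4$ depending only on $L_3$. So $y(g)c(g)$ is $(L_0+L_4)$-small modulo $K$. Hence $yc\in\fd$, a contradiction.
\end{proof}

If $N$ is invertible and $R$ has no finite residue field, then $K^*=K$, so every character vanishes outside the full congruence subgroup of its own level. For Noetherian rings with $R/NR$ finite we will see that $K^*/K$ is finite. In general, the support of a character need not be confined to the finite ideals of $R/K$.

\begin{Example}
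Let $V_1\subseteq V_2\subseteq\cdots$ be $\mathbb F_2$-spaces with compatible nondegenerate alternating forms and $\dim V_n=2n$. Define local rings $S_n=\mathbb F_2\oplus V_n\oplus\mathbb F_2\omega$ by $vv'=\langle v,v'\rangle\omega$ and $\omega V_n=\omega^2=0$. Put $S=\bigcup S_n$ and $R=S[c]/(c^2)$. Every nonzero ideal of $R$ contains $c\omega$. Let $\lambda:S\to\{\pm1\}$ be the additive character given by the coefficient of $\omega$, and let $G=\SL_3$.

For $h\in\SL_3(S)$, define a linear character of $G(R,cR)$ by $\theta_h(1+cX)=\lambda((hXh^{-1})_{21})$. Average over $h\in\SL_3(S_n)$, take a pointwise limit point as $n\to\infty$, and extend by zero. This gives a trace $\varphi$ on $\SL_3(R)=E(R)$.

We have $\theta_h(x_{12}(c))=\lambda(v_2w_1)$, where $v$ is the first column of $h$ and $w$ the second row of $h^{-1}$. The pair $(v,w)$ is uniformly distributed among the unimodular pairs with $wv=0$, and it has $21$ possible reductions over $\mathbb F_2$. For the reduction $v=(1,0,0)^t$, $w=(0,1,0)$ we get $w_1\equiv v_2$ modulo $\omega$, so $v_2w_1=0$. For any other reduction, one of $v_2,v_3,w_1,w_3$ is a unit. Then $(v_2,w_1)$ is uniformly distributed in its residue class, and the average of $\lambda(v_2w_1)$ is $0$ or $4^{-n}$. Hence $\varphi(x_{12}(c))=1/21$.

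Each $\theta_h$ is nontrivial on the finite group $G(R,c\omega R)=E(R,c\omega R)$. By Lemma \ref{lem:dec}, some character of level $0$ is therefore nonzero at $x_{12}(c)$, although $J(x_{12}(c))=cR$ is infinite.
\end{Example}

\subsection{Noetherian case}
In this subsection $R$ is Noetherian, $R/NR$ is finite and $\Gamma=E(R)$. Following \cite{ll}, an ideal $I$ is a \emph{depth ideal} if $R/I$ has no nonzero finite ideal. Put $D_I=\Gamma\cap C(R,I)$. Let $\operatorname{Irr}(I)$ be the set of classes of finite-dimensional irreducible unitary representations of $D_I$ which are trivial on $E(R,K)$ for some ideal $K$ of finite index in $I$.

\begin{Theorem}\label{thm:noeth}
The orbits of $\Gamma$ on $\operatorname{Irr}(I)$ are finite. For a depth ideal $I$ and an orbit $O\subseteq\operatorname{Irr}(I)$, put
\[\varphi_{I,O}(g)=\frac1{|O|}\sum_{\rho\in O}\frac{\operatorname{tr}\rho(g)}{\dim\rho}\quad(g\in D_I),\qquad\varphi_{I,O}(g)=0\quad(g\notin D_I).\]
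Then $(I,O)\mapsto\varphi_{I,O}$ is a bijection onto the set of characters of $E(R)$.
\end{Theorem}
\begin{proof}
\pt{step 1} Let $K\subseteq I$ be ideals with $I/K$ finite. Put $\Gamma_0=[\Gamma,\Gamma]E(R,K)$ and $A=D_K\cap\Gamma_0$. By Lemmas \ref{lem:move}(a) and \ref{lem:span}(a), $[\Gamma,\Gamma]$ contains $E(N^hR)$ for some $h$. As $R/N^hR$ is finite, so is $\Gamma/\Gamma_0$. The group $D_I/D_K$ embeds in a group of matrices over $R/K$ congruent to $1$ modulo $I/K$, so it is finite. Thus $A$ has finite index in $D_I$.

By \eqref{central} and Theorem \ref{thm:tv}, $[[D_K,\Gamma],\Gamma]\subseteq E(R,K)$. The three subgroups lemma gives $[A,\Gamma_0]\subseteq E(R,K)$. So $A/E(R,K)$ is abelian and its linear characters have finite $\Gamma$-orbits. Only finitely many irreducible representations of $D_I$ lie over each of them. This proves the first assertion.

\pt{step 2} Let $\varphi$ be a character of level $K$. Every $L$-ideal of $R$ has finite index. Hence $K^*/K$ is the largest finite ideal of $R/K$, and $I=K^*$ is a depth ideal. By Theorem \ref{thm:main}, $\varphi$ vanishes outside $D_I$.

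The finite group $\Gamma/\Gamma_0$ acts on the abelian algebra $\pi(A)''$ and fixes only scalars. So this algebra is finite-dimensional, and therefore so is $\pi(D_I)''$. The minimal central projections of $\pi(D_I)''$ are permuted transitively by $\Gamma$, and thus have equal traces. Hence $\varphi=\varphi_{I,O}$ for some orbit $O$.

\pt{step 3} Let $I$ be a depth ideal. We show that $\Gamma/D_I\subseteq\Gad(R/I)$ has no nontrivial finite conjugacy class. An element $g$ with finite class commutes with $x_\alpha(t)$ for all $\alpha$ and all $t$ in an additive subgroup $S$ of finite index in $R/I$. The associated primes of $R/I$ have infinite index. By B.~H.~Neumann's covering lemma, $S$ is not covered by finitely many of their cosets. So $S$ contains four elements whose differences are not zero divisors.

The entries of $\Ad(g)\Ad(x_\alpha(t))-\Ad(x_\alpha(t))\Ad(g)$ are polynomials in $t$ of degree at most $3$ vanishing at these four elements. Hence they are zero. The root subgroups generate $\Gad$ as an fppf sheaf, and $\Gad$ has trivial centre. Thus $g=1$.

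\pt{step 4} The function $\varphi_{I,O}$ is a trace. Its Hilbert space $L^2(\cM)$ is the orthogonal sum of the subspaces $\pi(g)\cM_0$, where $\cM_0=\pi(D_I)''$ and $g$ runs through $\Gamma/D_I$. Conjugation permutes these subspaces. By step 3, the centre of $\cM$ lies in $\cM_0$. It therefore consists of $\Gamma$-invariant central elements of $\cM_0$, and these are scalars because $O$ is a single orbit. So $\varphi_{I,O}$ is a character.

Its level $K$ is contained in $I$ and has finite index there, so $I=K^*$. The restriction to $D_I$ then determines $O$. This proves injectivity.
\end{proof}

By A.~A.~Suslin's theorem \cite{suslin}, $\SL_n(\Z[x_1,\dots,x_k])$ is generated by elementary matrices for $n\geq3$. Thus Theorem \ref{thm:noeth} describes the characters of all universal lattices.

\subsection{The case of a domain}
The passage from characters to actions below is the usual one, compare \cite[Section 3]{pt}.

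\begin{Corollary}\label{cor:domain}
Let $R$ be a countably infinite domain in which $N\neq0$, and let $\bar\Gamma$ be the image of $E(R)$ in $\Gad(R)$.
\begin{enumerate}[(a)]
\item An injective homomorphism from $\bar\Gamma$ to the unitary group of a finite factor $\cM$, whose image generates $\cM$, extends to an isomorphism from the group von Neumann algebra of $\bar\Gamma$ onto $\cM$.
\item Every faithful ergodic measure preserving action of $\bar\Gamma$ on a standard probability space $(X,\mu)$ is essentially free.
\end{enumerate}
\end{Corollary}
\begin{proof}
All $L$-ideals of $R$ are nonzero, so $0^*=0$. By \eqref{main}, a character of $E(R)$ of level $0$ vanishes outside $C(R,0)$. In (a) the character has level $0$, so it is the regular character of $\bar\Gamma$. This proves (a).

For (b), consider the trace $\varphi(g)=\mu(\operatorname{Fix}g)$ on $E(R)$. Its GNS representation is contained in $\int_X^\oplus\ell^2(\bar\Gamma x)\,d\mu(x)$. Suppose that $\Lambda=E(R,cR)$ has a nonzero fixed vector for some $c\neq0$. Then $\Lambda$ has finite orbits on a set of positive measure. By normality and ergodicity, almost all its orbits have the same size $n$. Faithfulness gives $\Ad(g)^{n!}=1$ for all $g\in\Lambda$.

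Apply this to $g=x_\gamma(ct)x_{-\gamma}(c)$ with $t\in R$. Since $R$ is an infinite domain, the identity also holds for an indeterminate $t$. This is impossible: the corresponding element of $\SL_2$ has transcendental trace, and the kernel of $\SL_2\to\Gad$ is finite. Hence $\varphi[E(R,cR)]=0$ for all $c\neq0$. By Lemma \ref{lem:dec}, $\varphi$ is an integral of characters of level $0$. So $\mu(\operatorname{Fix}g)=0$ for $1\neq g\in\bar\Gamma$.
\end{proof}

\end{document}
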